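\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[round]{natbib}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Superdiffusivity for an epidemic model]{Superdiffusivity for an epidemic model and for first passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the chain of transmissions which carries a supercritical SIR epidemic on $\Z^d$, $d\ge3$, to a distant site is superdiffusive: in almost every direction, its wandering exponent $\xi$ is at least $1/2+c/d$, where $c>0$ is an absolute constant. The same holds for the geodesics of first passage percolation on $\Z^d$, $d\ge 2$, for a large class of continuous passage times. For this, we establish the Kardar--Parisi--Zhang inequality $\chi\le2\xi-1$ in almost every direction, with no hypothesis on the limit shape or on the existence of exponents.
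\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

In the general epidemic of \citet{Mo}, one individual lives at each site of $\Z^d$. An infected individual sends germs to its neighbors at a constant rate during a random period, and is immune afterwards. A susceptible individual becomes infected when the first germ reaches it. \citet{Ku} showed that the infection can survive when $d\ge2$ and the rate exceeds a critical value. In that regime the infected region grows linearly and has a convex limit shape. This is due to \citet{CD88} for $d=2$, and to \citet*{ACS} for $d\ge3$. These proofs view infection times as the travel times of a first passage percolation model in which some bonds are closed.

A shape theorem tells when the infection reaches a distant site $x$, to first order. It does not tell by which route. Tracing back who infected whom gives a path from the origin to $x$, the geodesic of the percolation model. One expects this path to deviate from the straight line by $|x|^\xi$, and the infection time to deviate from its linear approximation by $|x|^\chi$. The predictions of \citet{HH} and \citet*{KPZ} are that $\chi=2\xi-1$, and that $\xi=2/3$ in the plane. A random walk has $\xi=1/2$, and the geodesic is called \emph{superdiffusive} if $\xi>1/2$. Whether this persists in high dimension, or stops at a finite upper critical dimension, is still debated in physics; see \citet{MMCR} and \citet{LGO}.

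For point-to-point geodesics on $\Z^d$, \citet*{LNP} proved $\xi\ge1/(d+1)$. For modified exponents, involving paths with a free endpoint and nearly optimal paths, they obtained $1/2$ in every dimension and $3/5$ in the plane. Superdiffusivity is also known for some planar models with exact symmetries or exact formulas \citep{Wu,Jo}. To our knowledge, it has not been proved for first passage percolation with independent passage times in any dimension $d\ge3$.

The relation $\chi=2\xi-1$ was proved by \citet{Ch}, and in greater generality by \citet{AD}, under the assumption that the exponents exist in a strong sense. That assumption requires exponential tails on the scale $|x|^{\chi+o(1)}$ and matching lower bounds, uniformly in the direction. It has not been verified for any law of the passage times on $\Z^d$.

In the present paper we prove that geodesics are superdiffusive in every dimension (Theorem~\ref{th:main}), and that $\chi\le2\xi-1$ holds unconditionally (Theorem~\ref{th:kpz}). Both statements hold in almost every direction, for the epidemic and for first passage percolation.

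Here is the idea of the second result. Suppose that geodesics stay in narrow tubes with a probability bounded below. Cutting a long geodesic into pieces shows that a narrow tube has a fair chance of containing a very fast path. Parallel tubes are independent, so such paths can be found near any prescribed segment, with overwhelming probability. We join two given points by a hierarchy of these paths, each of which corrects the aiming error of a longer one. This bounds the travel time from above, and subadditivity does the rest. Parallel tubes are already used by \citet{Wu}, \citet{Ch} and \citet{AD}. What removes their hypotheses, or the need for symmetry, is that we never estimate the probability of an unusually short travel time, and that the tubes supply all the concentration that we use.

To pass from $\chi\le2\xi-1$ to $\xi>1/2$ we need $\chi>0$. The published lower bounds on fluctuations in a general direction are logarithmic and planar \citep{NP,DHHX,El}. We therefore prove the auxiliary estimate that we need, by conditioning on the geodesic.

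Two recent lines of work are complementary to ours. \citet{OA} has announced strict convexity and differentiability of the planar limit shape for exponential passage times. \citet*{BSS} and \citet{AB} prove $\chi<1/2$ for rotationally invariant models. We do not use these results.

Section~\ref{sec:setup} defines the models and states the results. Section~\ref{sec:estimates} contains the estimates on travel times. The main theorems are proved in Section~\ref{sec:wandering}. Appendix~\ref{sec:appendix} proves an inequality on convex polytopes used in Section~\ref{sec:estimates}.

\section{The set-up: definitions and results}\label{sec:setup}

We write $o$ for the origin and $|\cdot|$ for the Euclidean norm. For $x\in\R^d$, the point $[x]\in\Z^d$ is obtained by rounding each coordinate down. We treat two models together.

\smallskip\noindent
\textbf{(E) The epidemic, $d\ge3$.} The durations of infection $T_x$, $x\in\Z^d$, are i.i.d.\ in $[0,\infty]$, with $P(T_o=0)<1$. Independently, each ordered pair of neighbors carries an exponential variable $e(x,y)$ of rate $\lambda$, and these are independent. The variable $e(x,y)$ is the delay between the infection of $x$ and the first germ sent from $x$ to $y$. The oriented bond $(x,y)$ is \emph{open} if $e(x,y)<T_x$, and its passage time is $e(x,y)$. We assume $\lambda>\lambda_c$, where $\lambda_c$ is the infimum of the rates for which, with positive probability, open paths from $o$ reach infinitely many sites.

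\smallskip\noindent
\textbf{(F) First passage percolation, $d\ge2$.} All bonds are open and unoriented, with i.i.d.\ passage times $e(x,y)=e(y,x)$. Their law has moments of all orders and a lower semicontinuous density on $(0,\infty)$. This includes the exponential, gamma and uniform laws.

\smallskip
We write $x\to y$ if an open path leads from $x$ to $y$. The \emph{travel time} $\tau(x,y)$ is the infimum of the passage times of these paths, and is $+\infty$ if there is none. The passage times have no atom, so on $\{x\to y\}$ the infimum is a.s.\ attained by a unique self-avoiding path, the \emph{geodesic}. In the epidemic started from $o$, site $x$ is infected at time $\tau(o,x)$, and the geodesic is the chain of transmissions that infects it. Let $\mu$ be the norm whose unit ball is the limit shape (see Proposition~\ref{prop:basic}).

For $x\ne o$, let $W(x)$ be the largest distance from a vertex of the geodesic from $o$ to $x$ to the line $\R x$. Put $W(x)=+\infty$ if $o\not\to x$. For a unit vector $\theta$, we define
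\begin{align*}
\xi(\theta)&=\inf\Bigl\{\alpha>0:\ \liminf_{t\to\infty}P\bigl(W([t\theta])\le t^\alpha\bigr)>0\Bigr\},\\
\chi(\theta)&=\limsup_{t\to\infty}\frac1{\log t}\,\log E\Bigl(\bigl|\tau(o,[t\theta])-\mu(t\theta)\bigr|\ \Big|\ o\to[t\theta]\Bigr).
\end{align*}
The definition of $\xi(\theta)$ follows \citet{NP}. The exponent $\chi(\theta)$ accounts for both the random fluctuations and the deviation of the mean from $\mu$. ``Almost every'' refers to Lebesgue measure on the sphere.

\begin{theorem}\label{th:main}
There is an absolute constant $c_*>0$ such that, in models (E) and (F),
\[
\xi(\theta)\ge\frac12+\frac{c_*}d\qquad\text{for almost every }\theta.
\]
In particular, for almost every $\theta$ and all $\alpha<1/2+c_*/d$,
\[
\limsup_{t\to\infty}P\bigl(W([t\theta])>t^\alpha\ \big|\ o\to[t\theta]\bigr)=1.
\]
\end{theorem}

\begin{theorem}\label{th:kpz}
In models (E) and (F), $\chi(\theta)\le2\xi(\theta)-1$ for almost every $\theta$.
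\end{theorem}

In the plane, we obtain for the geodesics themselves the value that \citet{LNP} found for a modified exponent.

\begin{corollary}\label{cor:plane}
In model (F) with $d=2$ and exponential passage times, $\xi(\theta)\ge3/5$ for almost every $\theta$.
\end{corollary}

Let us state the limits of these results. The exceptional null set is not identified, so no prescribed direction is covered. The large wandering is obtained along an unbounded sequence of distances, as in the definition of $\xi$. The constant $c_*$ is very small. We do not address the reverse inequality $\chi\ge2\xi-1$.

Below, $c$ and $C$ denote positive constants that may change from line to line. They may depend on the model, unless they are called absolute.

\section{Travel time estimates}\label{sec:estimates}

Since $\tau$ may be infinite, we first replace it by a finite subadditive process.

\begin{proposition}\label{prop:basic}
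There are a norm $\mu$ on $\R^d$ and a stationary family of nonnegative random variables $\vartheta(x,y)$, $V(x)$, $x,y\in\Z^d$, with the following properties.
\begin{enumerate}
\item[(a)] $\vartheta(x,z)\le\vartheta(x,y)+\vartheta(y,z)$, and $\vartheta(o,x)/\mu(x)\to1$ in probability as $|x|\to\infty$. Moreover $E\vartheta(o,x)\ge\mu(x)$.
\item[(b)] For every $q\ge1$, $E(V(o)^q)<\infty$ and $E(\vartheta(o,x)^q)\le C_q(1+|x|)^q$.
\item[(c)] If $x\to y$, then $|\tau(x,y)-\vartheta(x,y)|\le V(x)+V(y)$.
\item[(d)] $\inf_xP(o\to x)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
The last claim of (a) follows from the first two by Fatou's lemma, since $E\vartheta(o,x)\ge E\vartheta(o,nx)/n$. In model (F), take $\vartheta=\tau$ and $V=0$. Then (a) is the shape theorem \citep{CD81,Ke}, and (b) follows by bounding $\tau$ along a fixed path.

For model (E), all references are to \citet{ACS}. That paper defines approximate travel times $\widehat\tau(x,y)$, local times $u(x)$, and radii $\kappa(x)$ of boxes $B_x(\kappa(x))$ centered at $x$. The variables $u(x)$ and $\kappa(x)$ have all moments (Lemmas 4.6 and 4.11), and
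\begin{gather*}
\widehat\tau(x,z)\le\widehat\tau(x,y)+u(y)+\widehat\tau(y,z)\qquad\text{(Lemma 4.9)},\\
P\bigl(\widehat\tau(o,x)>C(|x|+n)\bigr)\le\exp(-cn^{1/d})\qquad\text{(Theorem 4.17)}.
\end{gather*}
Also $\widehat\tau(o,x)/\mu(x)\to1$ a.s.\ for a norm $\mu$ (Proposition 4.16 and Theorem 4.18). Put
\[
\vartheta(x,y)=\widehat\tau(x,y)+u(y),\qquad V(x)=u(x)+\max_{y\in B_x(\kappa(x))}\widehat\tau(x,y).
\]
Then (a) and (b) follow. If $x\to y$, there are two cases. Either
\[
\widehat\tau(x,y)\le\tau(x,y)\le u(x)+\widehat\tau(x,y)+u(y)\qquad\text{(Lemma 4.8)},
\]
or an open path joins $x$ to $y$ inside $B_x(\kappa(x))$ (Definition 4.2 and Remark 4.5). In the second case $\tau(x,y)\le u(x)$, by the definition of $u$. Both cases give (c). Finally, if $o$ reaches infinitely many sites and $x$ is reached from infinitely many sites, then a.s.\ $o\to x$ (Proposition 3.11). These two events are increasing and have positive probability (Proposition 2.1), so (d) follows from the FKG inequality (Remark 3.2).
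\end{proof}

The next estimate is the auxiliary bound announced in the introduction. Its proof is independent of Section~\ref{sec:wandering}, where it is used only in Subsection~\ref{sub:proofs}.

\begin{proposition}\label{prop:smallball}
There is an absolute constant $c_0>0$ such that, for every $x\ne o$ and every interval $J\subset\R$ of length $|J|\ge1$,
\[
P(\tau(o,x)\in J)\le C\,|J|\,|x|^{-c_0/d}.
\]
Consequently $\chi(\theta)\ge c_0/d$ for every $\theta$.
\end{proposition}

We deduce it from a statement on polytopes. For integers $a\le b$, write $(a,b]=\{a+1,\dots,b\}$. For a vector $w$ and an interval $I$ of integers, write $w_I=(w_i)_{i\in I}$ and $w(I)=\sum_{i\in I}w_i$. Suppose that a number $B(I)\in(0,\infty]$ is given for each nonempty interval $I\subset(0,n]$, and that it is finite when $I$ is a singleton. Define
\begin{equation}\label{eq:polytope}
\cK_I=\bigl\{w\in[0,\infty)^I:\ w(J)\le B(J)\text{ for all intervals }J\subset I\bigr\}.
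\end{equation}
Let $Z(a,b)$ be the volume of $\cK_{(a,b]}$, with $Z(a,a)=1$.

\begin{theorem}\label{th:polytope}
Let $n\ge8$, $A\ge1$, $u_0>0$, and let $w$ be uniform on $\cK_{(0,n]}$. Assume that
\begin{gather}
Z(0,a)Z(a,n)\le n^AZ(0,n)\qquad\text{for all }0\le a\le n,\label{eq:cut}\\
\frac1n\sum_{i=1}^nP(w_i<2u_0)\le\frac1{64}.\label{eq:room}
\end{gather}
Then the density of $w_1+\dots+w_n$ is at most $CAu_0^{-1}n^{-c/A}$, where $c$ and $C$ are absolute.
\end{theorem}

The proof is in Appendix~\ref{sec:appendix}.

\begin{proof}[Proof of Proposition~\ref{prop:smallball}]
We may assume $|x|\ge8$.

\emph{(i) Labels.} Let $f$ be the density of the passage times. For each bond, independently, with passage time $e$, draw $U$ uniformly in $(0,f(e))$. Let $(l,r)$ be the component of the open set $\{f>U\}$ that contains $e$. It is bounded because $f$ is integrable. The pair $(e,U)$ is uniform under the graph of $f$. Hence, given its \emph{label} $(l,r)$, the passage time is uniform on $(l,r)$.

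\emph{(ii) The polytope of a path.} Fix a self-avoiding path $\Gamma=(z_0,\dots,z_n)$ from $o$ to $x$. Let $e_i$ and $(l_i,r_i)$ be the passage time and the label of its $i$th bond, and let $w_i=e_i-l_i$. Let $\cF_\Gamma$ be generated by all the labels, all the $T_z$, and the passage times of the bonds not in $\Gamma$. Given $\cF_\Gamma$, the vector $w$ is uniform on a box, whose volume we call $Q$.

For $j<k$, let $B_0(j,k)$ be the infimum of the passage times of the open paths from $z_j$ to $z_k$ that use no bond of $\Gamma$. Put
\[
B((j,k])=\min_{j'\le j,\ k'\ge k}B_0(j',k')-\sum_{j<i\le k}l_i .
\]
For a singleton $\{i\}$, replace this value by its minimum with $r_i-l_i$ and, in model (E), with $T_{z_{i-1}}-l_i$. These numbers are $\cF_\Gamma$-measurable, and they define polytopes by \eqref{eq:polytope}. If $\Gamma$ is the geodesic, then $w\in\cK_{(0,n]}$, since passage times are nonnegative. In particular, we may discard the case where some $B(I)\le0$.

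We claim that, up to null sets,
\begin{equation}\label{eq:subgeo}
w_{(a,b]}\in\cK_{(a,b]}\quad\Longrightarrow\quad(z_a,\dots,z_b)\text{ is a geodesic}.
\end{equation}
Indeed, this subpath is then open. Define $\psi(z_j)=\sum_{a<i\le\min(j,b)}e_i$. Any open path from $z_a$ to $z_b$ splits into bonds of $\Gamma$ and pieces that join two vertices of $\Gamma$ without using its bonds. A bond or a piece going from $z_j$ to $z_k$ takes time at least $\psi(z_k)-\psi(z_j)$. For bonds, and for $k\le j$, this is clear. For a piece with $j<k$, it follows from the constraint on $(j,k]\cap(a,b]$. Summing proves \eqref{eq:subgeo}.

Thus, given $\cF_\Gamma$, the path $\Gamma$ is the geodesic with probability $Z(0,n)/Q$. Given also that it is, $w$ is uniform on $\cK_{(0,n]}$ and $\tau(o,x)=\sum_il_i+\sum_iw_i$.

\emph{(iii) Condition \eqref{eq:cut}.} Let $R_a=Z(0,a)Z(a,n)/Z(0,n)$. By \eqref{eq:subgeo},
\begin{align*}
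E(R_a;\ \Gamma\text{ is the geodesic})&\le E\bigl(Z(0,a)Z(a,n)/Q\bigr)\\
&\le P\bigl((z_0,\dots,z_a)\text{ and }(z_a,\dots,z_n)\text{ are geodesics}\bigr).
\end{align*}
Fix a site $z$ and sum over all pairs $(\Gamma,a)$ with $z_a=z$. By uniqueness of geodesics, the right sides add up to at most $1$. Therefore, with $\Gamma$ now the geodesic,
\[
E\Bigl(\sum_{0<a<n}R_a|z_a|^{-d-1};\ o\to x\Bigr)\le\sum_{z\ne o}|z|^{-d-1}<\infty.
\]
We have $|z_a|\le n$ and $n\ge|x|$. By Markov's inequality, \eqref{eq:cut} with $A=d+2$ fails with probability at most $C/|x|$.

\emph{(iv) Condition \eqref{eq:room}.} Call a bond \emph{tight} if $e-l<2u_0$. Bonds are tight independently, with a probability $\rho$ that tends to $0$ with $u_0$. Let $\mathcal B$ be the event that, for some $n\ge|x|$, a self-avoiding path of length $n$ from $o$ has at least $n/128$ tight bonds. For $u_0$ small,
\[
P(\mathcal B)\le\sum_{n\ge|x|}(4d)^n\rho^{n/128}\le C2^{-|x|}.
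\]
The left side of \eqref{eq:room} is at most $1/128$ plus the conditional probability of $\mathcal B$, given $\cF_\Gamma$ and that $\Gamma$ is the geodesic. So \eqref{eq:room} fails with probability at most $128P(\mathcal B)$.

Theorem~\ref{th:polytope} now gives $P(\tau(o,x)\in J)\le C/|x|+C|J||x|^{-c/(d+2)}$, with $c$ absolute. This is the first claim. For the second, use Proposition~\ref{prop:basic}(d) and take $J$ centered at $\mu(t\theta)$, of length a small multiple of $t^{c_0/d}$.
\end{proof}

\section{The wandering exponent}\label{sec:wandering}

Fix $\alpha\in[1/2,1)$, $p\in(0,1)$, $t_0\ge1$ and $\gamma\in(2\alpha-1,1)$. Let $\cG$ be the cone of all $x\in\R^d\setminus\{o\}$ such that
\begin{equation}\label{eq:confined}
P\bigl(W([tx])\le|tx|^\alpha\bigr)\ge p\qquad\text{for all $t>0$ with }|tx|\ge t_0 .
\end{equation}
Subsections~\ref{sub:direction}--\ref{sub:closing} prove the following.

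\begin{proposition}\label{prop:key}
For every $\omega\in\cG$ outside a cone of Lebesgue measure zero,
\[
E\bigl|\vartheta(o,[R\omega])-\mu(R\omega)\bigr|=O(R^\gamma)\qquad\text{as }R\to\infty.
\]
\end{proposition}

\subsection{A regular direction}\label{sub:direction}

By the theorems of Alexandrov and Rademacher \citep[see][]{EG}, at almost every point the convex function $\mu$ has a second order Taylor expansion and the Lipschitz function $\operatorname{dist}(\cdot,\cG)$ is differentiable. The set of such points is a cone. We fix one of them, $\omega\in\cG$, and normalize it so that $\mu(\omega)=1$.

Let $h$ be the differential of $\mu$ at $\omega$. It is a linear form with $h(\omega)=1$ and $h\le\mu$. For $h(x)>0$, we define the transverse part and the slope of $x$ by
\[
x^\perp=x-h(x)\omega\in\ker h,\qquad s(x)=|x^\perp|/h(x).
\]
We call $h(x)$ the \emph{length} of $x$. If $s(x)\le1$, then $|x|\le Ch(x)$, and the Taylor expansion and homogeneity give a constant $C_0$ such that
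\begin{equation}\label{eq:curv}
0\le\mu(x)-h(x)\le C_0|x^\perp|^2/h(x).
\end{equation}

We put $\beta=(1+\gamma)/2$, so that $\max(\alpha,\gamma)<\beta<1$. We fix $\alpha'\in(\alpha,\beta)$, $b\in(0,1/4)$, an integer $K$ and $\eps>0$ such that
\begin{equation}\label{eq:constants}
(2b)^{\gamma/2}\le\frac14,\qquad\eta:=K^{\beta-1}\le\frac1{800},\qquad\eps<\min\Bigl(\frac\gamma8,\beta-\alpha'\Bigr).
\end{equation}
The function $\operatorname{dist}(\cdot,\cG)$ is minimal at $\omega$, so $\operatorname{dist}(\omega+y,\cG)=o(|y|)$. Since $\cG$ is a cone, we may rescale the approximating points to have the right length. Hence there is $s_0\in(0,1/4]$ such that
\begin{equation}\label{eq:density}
s(x)\le2s_0\quad\Longrightarrow\quad\exists\,x'\in\cG:\ \ h(x')=h(x),\ \ |x'-x|\le\tfrac b4|x^\perp|.
\end{equation}
Let $\cG_0=\{x\in\cG:h(x)\ge1,\ s(x)\le4s_0\}$. From now on, constants may depend on all these choices.

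\subsection{Fast paths in parallel tubes}

For $x\in\R^d$, let $m(x)$ be the smallest $m\ge0$ such that
\[
P\bigl(\mu(x)+m<\tau(o,[x])<\infty\bigr)\le p/2 .
\]
The function $m$ is bounded on bounded sets. By Proposition~\ref{prop:basic}(a) and (c), $m(x)=o(|x|)$ as $|x|\to\infty$.

Let $c_1$ be the maximum of $|h|$ on the ball of radius $\sqrt d$. For $y\in\R^d$ and $x\in\cG_0$, let $H(y,x)$ be the event that there are $y_1,y_2\in\Z^d$ with
\begin{gather}
|y_1-y|\le h(x)^{\alpha'},\qquad|y_2-y-x|\le h(x)^{\alpha'},\label{eq:H1}\\
|h(y_1-y)|\le2c_1,\qquad|h(y_2-y-x)|\le2c_1,\label{eq:H2}\\
\tau(y_1,y_2)\le\mu(x)+m(Kx)/K.\label{eq:H3}
\end{gather}

\begin{lemma}\label{lem:tubes}
For all $y\in\R^d$ and all $x\in\cG_0$ with $h(x)$ large enough,
\[
P(H(y,x))\ge1-\exp\bigl(-c\,h(x)^{\alpha'-\alpha}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tubes}]
Let $\ell=h(x)$. By \eqref{eq:confined} and the definition of $m$, the following holds with probability at least $p/2$. The geodesic from $o$ to $[Kx]$ exists, stays within distance $|Kx|^\alpha$ of the line $\R[Kx]$, and takes time at most $K\mu(x)+m(Kx)$. On this event, each of its vertices $z$ with $0\le h(z)\le K\ell$ is within distance $C\ell^\alpha$ of the point $(h(z)/\ell)x$.

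For $0\le i<K$, consider the piece of the geodesic that ends at its first vertex with $h\ge(i+1)\ell-c_1$, and starts at the last earlier vertex with $h\le i\ell+c_1$. This piece lies in the slab $\{i\ell<h<(i+1)\ell\}$. So the $K$ pieces are disjoint, and one of them takes time at most $\mu(x)+m(Kx)/K$. For some deterministic $i$, the $i$th piece exists and has all these properties with probability at least $p/(2K)$.

Translating by lattice vectors, we find $r=C\ell^\alpha$ such that, for every $y'\in\R^d$, the following event $H'(y')$ has probability at least $p/(2K)$:
\begin{quote}
some open path, of passage time at most $\mu(x)+m(Kx)/K$, stays within distance $r$ of the segment $[y',y'+x]$; its endpoints are within distance $r$ of $y'$ and of $y'+x$, and their values of $h$ are within $2c_1$ of $h(y')$ and of $h(y'+x)$.
\end{quote}
This event depends only on the variables attached to the sites and bonds of the tube of radius $r$ around the segment.

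Let $f\in\ker h$ be a unit vector. Since $s(x)\le1$, the distance from $f$ to the line $\R x$ is bounded below. Hence, for a large constant $C'$, the tubes based at the points $y+jC'rf$, $j=0,1,\dots$, are disjoint, and the events $H'(y+jC'rf)$ are independent. Each of those with $(jC'+1)r\le\ell^{\alpha'}$ implies $H(y,x)$. There are at least $c\ell^{\alpha'-\alpha}$ of them.
\end{proof}

\subsection{Joining two points}

Lemma~\ref{lem:tubes} uses a bound on $m$ at scale $K\ell$ to produce fast paths at scale $\ell$. We now use these paths to bound $m$ in turn. Define
\[
\varphi(x)=h(x)^\gamma+s(x)h(x)^\beta,\qquad\Psi(x)=h(x)^\gamma+|x^\perp|^2/h(x).
\]
Fix $\delta\in(0,1]$, and let $M=M(\delta)$ be the smallest nonnegative number such that
\begin{equation}\label{eq:M}
m(x)\le\delta h(x)+M\varphi(x)\qquad\text{for all }x\in\cG_0 .
\end{equation}
It is finite because $m(x)=o(|x|)$. Our aim is to bound it uniformly in $\delta$. \emph{No constant or threshold below depends on $\delta$ or $M$.}

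Since $\varphi(Kx)\le K^\beta\varphi(x)$, we have
\begin{equation}\label{eq:contract}
m(Kx)/K\le\delta h(x)+\eta M\varphi(x)\qquad(x\in\cG_0).
\end{equation}
We measure travel times through the excess
\[
\cE(y,z)=\vartheta(y,z)-(1+\delta)h(z-y),
\]
which is subadditive because $h$ is linear.

Let $R$ be large and $\Lambda=R^\eps$. By Proposition~\ref{prop:basic}(b), outside an event whose probability decays faster than any power of $R$,
\begin{equation}\label{eq:crude}
V(y)\le\Lambda\ \text{ and }\ \vartheta(y,z)\le\Lambda(1+|y-z|)\quad\text{for all }y,z\in\Z^d\text{ with }|y|,|z|\le2R^3 .
\end{equation}
Suppose that \eqref{eq:crude} holds and that some event $H(y,x)$ provides points $y_1,y_2$ in this ball. Then Proposition~\ref{prop:basic}(c), \eqref{eq:H2}, \eqref{eq:H3} and \eqref{eq:contract} give
\begin{equation}\label{eq:fast}
\cE(y_1,y_2)\le\mu(x)-h(x)+\eta M\varphi(x)+3\Lambda .
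\end{equation}

Call a pair $(y,z)$ of sites \emph{admissible} if
\[
h(z-y)\ge1,\qquad s(z-y)\le s_0,\qquad|y|+h(z-y)^2\le R^3 .
\]

\begin{lemma}\label{lem:steer}
Let $M'=16C_0+6\eta M$. For $R$ large, there is an event $\Omega_R$ of probability at least $1-R^{-3}$ on which \eqref{eq:crude} holds and every admissible pair satisfies
\begin{equation}\label{eq:steer}
\cE(y,z)\le M'\,\Psi(z-y)+\Lambda^4h(z-y)^{\gamma/2}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:steer}]
Let $(y,z)$ be admissible, and write $x=z-y$, $\ell=h(x)$. When $\ell>\Lambda^2$, put $x^*=(1-2b)\ell\omega+x^\perp$, whose slope is at most $2s_0$. By \eqref{eq:density} we can choose, deterministically, $x'\in\cG$ such that
\[
h(x')=(1-2b)\ell,\qquad|x'-x^*|\le\tfrac b4|x^\perp| .
\]
Then $|x'^\perp|\le2|x^\perp|$ and $x'\in\cG_0$. Let $\Omega_R$ be the event that \eqref{eq:crude} holds and that $H(y+b\ell\omega,x')$ occurs for all admissible pairs with $\ell>\Lambda^2$. The number of pairs is polynomial in $R$, so Lemma~\ref{lem:tubes} gives the bound on $P(\Omega_R)$.

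On $\Omega_R$ we argue by induction on the length. If $\ell\le\Lambda^2$, then \eqref{eq:crude} gives $\cE(y,z)\le\Lambda^4$. Otherwise, let $y_1,y_2$ be provided by $H(y+b\ell\omega,x')$.

\emph{The middle piece.} By \eqref{eq:curv}, $\mu(x')-h(x')\le8C_0|x^\perp|^2/\ell$. Since $2\beta-1=\gamma$,
\[
\varphi(x')\le\ell^\gamma+4|x^\perp|\ell^{\beta-1}\le\ell^\gamma+2\bigl(\ell^\gamma+|x^\perp|^2/\ell\bigr)\le3\Psi(x).
\]
So \eqref{eq:fast} yields
\begin{equation}\label{eq:middle}
\cE(y_1,y_2)\le\tfrac12M'\Psi(x)+3\Lambda .
\end{equation}

\emph{The two ends.} Let $v$ be $y_1-y$ or $z-y_2$. By \eqref{eq:H1}, these vectors are within distance $\ell^{\alpha'}$ of $b\ell\omega$ and of $b\ell\omega+(x^*-x')$ respectively. Using also \eqref{eq:H2}, we get for $R$ large
\[
b\ell/2\le h(v)\le2b\ell,\qquad|v^\perp|\le\tfrac b4|x^\perp|+C\ell^{\alpha'}.
\]
Hence $s(v)\le s_0/2+C\ell^{\alpha'-1}\le s_0$. Also $|y_2|+h(v)^2\le|y|+C\ell+\ell^2/4\le|y|+\ell^2$. So $(y,y_1)$ and $(y_2,z)$ are admissible, with length at most $\ell/2$. By \eqref{eq:constants}, and because $2\alpha'-1<\gamma$,
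\[
\Psi(v)\le(2b\ell)^\gamma+\frac b4\,\frac{|x^\perp|^2}\ell+C\ell^{2\alpha'-1}\le\frac14\Psi(x),\qquad h(v)^{\gamma/2}\le\frac14\ell^{\gamma/2}.
\]
By the induction hypothesis, the two ends together have excess at most one half of the right side of \eqref{eq:steer}. By \eqref{eq:middle}, so does the middle piece. Subadditivity concludes the proof.
\end{proof}

\subsection{Closing the estimate}\label{sub:closing}

The term $|x^\perp|^2/h(x)$ in \eqref{eq:steer} is too large to recover \eqref{eq:M}. When $x\in\cG_0$, however, we can cover almost all of the distance with one fast path parallel to $x$, and use Lemma~\ref{lem:steer} only near the endpoints.

\begin{lemma}\label{lem:close}
There are constants $R_0$ and $C_1$ such that, for every $x\in\cG_0$ with $R:=h(x)\ge R_0$, with probability at least $1-R^{-2}$,
\begin{equation}\label{eq:close}
\vartheta(o,[x])+V(o)+V([x])\le\mu(x)+\delta h(x)+\bigl(\tfrac12M+C_1\bigr)\varphi(x).
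\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
\emph{(i) Suppose $s(x)>s_0/4$.} We work on $\Omega_R\cap H(o,x)$, which has probability at least $1-R^{-2}$. We bound the middle piece by \eqref{eq:fast} and the two ends by \eqref{eq:crude}. The left side of \eqref{eq:close} is then at most
\[
\mu(x)+\delta h(x)+\eta M\varphi(x)+C\Lambda R^{\alpha'} .
\]
Since $\eps<\beta-\alpha'$ and $\varphi(x)\ge s_0R^\beta/4$, the last term is at most $\varphi(x)$ for $R$ large.

\emph{(ii) Suppose $s(x)\le s_0/4$.} Let
\[
\ell'=\min\bigl(R/4,\ R^\beta/s(x)\bigr),\qquad t=\ell'/R,
\]
so that $\ell'\ge R^\beta$ for $R$ large. We work on $\Omega_R\cap H(tx,(1-2t)x)$, which again has probability at least $1-R^{-2}$. Both $\mu-h$ and $\varphi$ are nondecreasing along the ray through $x$. So \eqref{eq:fast} gives
\[
\cE(y_1,y_2)\le\mu(x)-h(x)+\eta M\varphi(x)+3\Lambda .
\]
Let $v$ be $y_1$ or $[x]-y_2$. It is within distance $CR^{\alpha'}$ of $tx$, and
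\[
\ell'/2\le h(v)\le R,\qquad|v^\perp|\le s(x)\ell'+CR^{\alpha'}\le2R^\beta .
\]
Hence $s(v)\le2s(x)+CR^{\alpha'-\beta}\le s_0$, and the pairs $(o,y_1)$ and $(y_2,[x])$ are admissible. Moreover,
\[
\Psi(v)\le R^\gamma+8R^{2\beta}/\ell'\le33R^\gamma+8s(x)R^\beta\le33\varphi(x).
\]
By Lemma~\ref{lem:steer} and subadditivity, the left side of \eqref{eq:close} is at most
\[
\mu(x)+\delta h(x)+(\eta M+66M')\varphi(x)+C\Lambda^4R^{\gamma/2}.
\]
By \eqref{eq:constants}, the last term is at most $R^\gamma\le\varphi(x)$ for $R$ large, and
\[
\eta M+66M'=397\eta M+1056C_0\le M/2+1056C_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Increase $R_0$ so that $R_0^{-2}\le p/2$. By Lemma~\ref{lem:close} and Proposition~\ref{prop:basic}(c),
\[
m(x)\le\delta h(x)+(M/2+C_1)\varphi(x)\qquad\text{for }x\in\cG_0,\ h(x)\ge R_0 .
\]
On the rest of $\cG_0$, $m$ is bounded by a constant $C_2$, while $\varphi\ge1$. The minimality of $M$ gives $M\le\max(C_2,M/2+C_1)$. Since $M$ is finite, $M\le\max(C_2,2C_1)$, for every $\delta\in(0,1]$.

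We now apply Lemma~\ref{lem:close} with $x=R\omega$ and $\delta=1/R$. It gives
\[
P\bigl(\vartheta(o,[R\omega])>\mu(R\omega)+CR^\gamma\bigr)\le R^{-2}.
\]
Let $X=\vartheta(o,[R\omega])-\mu([R\omega])$. By Proposition~\ref{prop:basic}(b) and the Cauchy--Schwarz inequality, $E(X^+)\le CR^\gamma$. By Proposition~\ref{prop:basic}(a), $EX\ge0$. Hence $E|X|\le2E(X^+)\le CR^\gamma$. Finally, $|\mu([R\omega])-\mu(R\omega)|\le C$.
\end{proof}

\subsection{Proofs of the main results}\label{sub:proofs}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:kpz}]
Apply Proposition~\ref{prop:key} to all rational $\alpha$ and $\gamma$ as above, with $p=1/k$ and $t_0=k$, $k\ge2$. The union of the exceptional cones meets the sphere in a null set. Let $\theta$ be outside it.

Suppose that $\xi(\theta)<1$, and take rationals $\alpha\in[1/2,1)$ with $\alpha>\xi(\theta)$, and $\gamma\in(2\alpha-1,1)$. Then $\theta\in\cG$ for some $k$. Proposition~\ref{prop:key}, with Proposition~\ref{prop:basic}(b)--(d), gives $\chi(\theta)\le\gamma$. Therefore
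\[
\chi(\theta)\le\max(0,2\xi(\theta)-1).
\]
This also holds if $\xi(\theta)\ge1$, since $\chi(\theta)\le1$ by Proposition~\ref{prop:basic}. By Proposition~\ref{prop:smallball}, $\chi(\theta)\ge c_0/d>0$. Hence
\[
c_0/d\le\chi(\theta)\le2\xi(\theta)-1 .
\]
This proves Theorem~\ref{th:kpz}, and the first claim of Theorem~\ref{th:main} with $c_*=c_0/2$. The second claim follows from the definition of $\xi$ and Proposition~\ref{prop:basic}(d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
We use a version of the bound $\chi\ge(1-\xi)/2$ of \citet{WA} and \citet{NP}. Let $\xi(\theta)<\alpha<1$, so that $P(W([t\theta])\le t^\alpha)\ge p>0$ for large $t$. Write $\tau=\tau(o,[t\theta])$, $\mu_t=\mu(t\theta)$ and $\zeta=t^{-(1+\alpha)/2}$. We claim that $E|\tau-\mu_t|\ge c\zeta t$.

This is clear if $P(\tau>(1+\zeta/4)\mu_t)\ge p/4$. Otherwise, by the shape theorem, with probability at least $p/2$ we have $\tau\le(1+\zeta/4)\mu_t$ and the geodesic lies in a fixed rectangle containing at most $Ct^{1+\alpha}$ bonds. Multiply the passage times of these bonds by $1-\zeta$. Under the new law, $\tau\le(1-\zeta/2)\mu_t$ with probability at least $p/2$. The density of the new law with respect to $P$ has second moment at most $(1-\zeta^2)^{-Ct^{1+\alpha}}$, which is bounded. By the Cauchy--Schwarz inequality, $P(\tau\le(1-\zeta/2)\mu_t)\ge c$, and the claim follows.

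Thus $\chi(\theta)\ge(1-\xi(\theta))/2$. With Theorem~\ref{th:kpz}, this gives $\xi(\theta)\ge3/5$ for almost every $\theta$.
\end{proof}

\appendix
\section{}\label{sec:appendix}

Here we prove Theorem~\ref{th:polytope}. Throughout, $w$ is uniform on $\cK_{(0,n]}$, and $\mathrm{Ent}$ denotes differential entropy. We build, scale by scale, a modification of $w$ which lowers its sum by a power of $n$ and loses only $O(A)$ entropy. The proof uses three classical facts.
\begin{itemize}
\item Marginals of log-concave functions are log-concave \citep{Pr}.
\item The property $F(s\vee s')F(s\wedge s')\ge F(s)F(s')$ of a nonnegative function is preserved by integrating out coordinates \citep{KR}.
\item If a real variable $S$ has a log-concave density and variance $\sigma^2$, then its density is at most $1/\sigma$, and $P(|S-ES|>t\sigma)\le e^{1-t}$ for $t\ge0$ \citep{LV}.
\end{itemize}

\begin{definition}\label{def:acc}
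An \emph{acceleration} of an interval $I$ is a random vector $w'\in\cK_I$, built from $w_I$ and independent extra randomness, such that $w'(J)\le w(J)$ for every initial or final segment $J$ of $I$. Its \emph{gain} is $\Delta=w(I)-w'(I)\ge0$. It is a \emph{$(u,k)$-acceleration} if $w'$ has a density and
\[
E\min(\Delta,u)\ge\tfrac34u,\qquad\mathrm{Ent}(w_I)-\mathrm{Ent}(w')\le k .
\]
\end{definition}

\begin{lemma}\label{lem:add}
(i) If $I\subset I'$, a $(u,k)$-acceleration of $I$ becomes one of $I'$ when the other coordinates are left unchanged.

(ii) If two disjoint subintervals of $I'$ have $(u,k)$-accelerations, then $I'$ has a $(2u,2k)$-acceleration.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:add}]
Let $v\in\cK_{I'}$ be a random vector of finite entropy with $v_I=w_I$. Let $v'$ be obtained by replacing $v_I$ with its acceleration $w'$, using fresh randomness. An interval not contained in $I$ meets $I$ in an initial or final segment, possibly empty. So does an initial or final segment of $I'$. Hence $v'\in\cK_{I'}$, and the sums over initial and final segments of $I'$ do not increase. Also
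\[
\mathrm{Ent}(v_{I'\setminus I}\mid w')\ge\mathrm{Ent}(v_{I'\setminus I}\mid w',w_I)=\mathrm{Ent}(v_{I'\setminus I}\mid w_I).
\]
By the chain rule, $\mathrm{Ent}(v)-\mathrm{Ent}(v')\le\mathrm{Ent}(w_I)-\mathrm{Ent}(w')$. Taking $v=w_{I'}$ gives (i). For (ii), apply this twice and use $\min(\Delta_1+\Delta_2,2u)\ge\min(\Delta_1,u)+\min(\Delta_2,u)$.
\end{proof}

A \emph{block} of level $i\ge1$ is an interval $I=(a,a+4^i]\subset(0,n]$. Its \emph{children} are its four consecutive quarters $I_1,I_2,I_3,I_4$. For a given block, we write
\[
I_1=(a,a'],\quad I_2=(a',b'],\quad I_3=(b',b],\qquad X=w(I_2),\quad Y=(w_{I_1},w_{I_3}).
\]
Let $p_{a,b}$ be the density of $w_{(a,b]}$. The \emph{defect} of $I$ is
\[
\mathrm{def}(I)=\inf_\Phi E\bigl|\log p_{a,b}(w_{(a,b]})-\Phi(Y)\bigr|,
\]
where the infimum is over measurable functions. It measures how far $w_{I_2}$ is from being uniform given $Y$.

The next lemma is the inductive step. If $X$ is spread out given $Y$, we can lower it cheaply. If it is not, an acceleration of $I_2$ is visible, and so we recover some entropy by choosing at random where to accelerate.

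\begin{lemma}\label{lem:step}
Let $I$ be a block such that $I_2$ and $I_4$ have $(u,k)$-accelerations. Then $I$ has a $(u,k')$-acceleration with
\[
k'=\max\bigl(\mathrm{def}(I)+\log2,\ k-\tfrac1{512}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The pair $(X,Y)$ has a log-concave density $f$. The function
\[
G(t)=\int\min\bigl(f(x,y),f(x-t,y)\bigr)\,dx\,dy
\]
is log-concave, and $G(0)=1$. Hence $G(3u)\le G(u)^3$.

\emph{(i) Suppose $G(u)<3/4$.} Let $z(y)=\sup\{x:f(x,y)>f(x-3u,y)\}$. Since $f(\cdot,y)$ is unimodal, $f(x,y)-f(x-3u,y)$ is nonnegative for $x<z(y)$ and nonpositive for $x>z(y)$. Integrating its positive part gives
\[
P\bigl(z(Y)-3u\le X\le z(Y)\bigr)=1-G(3u)>1/2 .
\]
Let $\phi(x,y)$ be the number $1+(x-z(y))/(4u)$, truncated to $[0,1]$. Let $w^{(2)}$ and $w^{(4)}$ be the given accelerations of $I_2$ and $I_4$, extended to $I$. The first turns $(X,Y)$ into $(X-\Delta,Y)$, and the second leaves $(X,Y)$ unchanged. On the event above, $\phi(X,Y)-\phi(X-\Delta,Y)\ge\min(\Delta,u)/(4u)$, and this difference is always nonnegative. Since $E(u-\min(\Delta,u))\le u/4$,
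\[
E\phi(X,Y)-E\phi(X-\Delta,Y)\ge\tfrac14\bigl(\tfrac12-\tfrac14\bigr)=\tfrac1{16}.
\]
So the laws of $w^{(2)}$ and $w^{(4)}$ are at total variation distance at least $1/16$.

Let $w'$ be $w^{(2)}$ or $w^{(4)}$, according to a fair coin. Its entropy exceeds the average of their entropies by the average of their relative entropies with respect to $w'$. By Pinsker's inequality, this excess is at least $2(1/32)^2=1/512$. Thus $w'$ is a $(u,k-1/512)$-acceleration.

\emph{(ii) Suppose $G(u)\ge3/4$.} Let $g(x,y)=\min(f(x,y),f(x-u,y))$. Put $X'=X-u$ with probability $g(X,Y)/f(X,Y)$, and $X'=X$ otherwise. Then $P(X'=X-u)=G(u)\ge3/4$. The density of $(X',Y)$ is
\[
f(x,y)-g(x,y)+g(x+u,y)=:\rho(x,y)f(x,y),
\]
where $0\le\rho\le2$ and $E(\rho(X,Y)\mid Y)=1$.

We lift this move to $w_{I_2}$ by a Knothe--Rosenblatt coupling. Let $\mathcal S$ be the set of $(S_0,\dots,S_n)\in\R^{n+1}$ whose sequence of increments belongs to $\cK_{(0,n]}$. It is defined by upper bounds on differences of coordinates. So it is stable under coordinatewise maximum and minimum, and under adding a constant to all coordinates. For a nonempty set $U$ of indices, let $F_U(s)$ be the volume of the slice $\{S\in\mathcal S:S_U=s\}$. By the second fact above,
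\[
F_U(s\vee s')F_U(s\wedge s')\ge F_U(s)F_U(s').
\]
For $j\notin U$ and $F_U(s)>0$, let $q_j(s)$ be the quantile function of the density $F_{U\cup\{j\}}(s,\cdot)/F_U(s)$. By the inequality for $U\cup\{j\}$, these densities are ordered in likelihood ratio when $s'\le s$, so that $q_j(s')\le q_j(s)$. They also commute with adding constants. Therefore
\begin{equation}\label{eq:order}
s-u\le s'\le s\quad\Longrightarrow\quad q_j(s)-u\le q_j(s')\le q_j(s).
\end{equation}

Let $S$ be the sequence of partial sums of $w$, normalized by $S_a=0$. The pair $(X,Y)$ determines $S_j$ for $a\le j\le a'$ and $b'\le j\le b$. The values $S_j$ for $a'<j<b'$ are then generated one at a time, by applying the functions $q_j$ to independent uniform variables. These variables are independent of $(X,Y)$, and are functions of $w_{(a,b]}$. Run the same procedure with the same uniform variables, starting from $(X',Y)$, and call the result $S'$. Let $w'$ be its sequence of increments on $(a,b]$.

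If $X'=X$, then $S'=S$. Otherwise $S'=S$ on $[a,a']$ and $S'=S-u$ on $[b',b]$, while $S-u\le S'\le S$ in between, by \eqref{eq:order} and induction. Hence no sum over an initial or final segment of $(a,b]$ increases. The density of $w'$ is $\rho\,p_{a,b}$, so $w'\in\cK_{(a,b]}$. It is thus an acceleration of $(a,b]$, with gain $X-X'$. Finally, for every integrable $\Phi(Y)$,
\begin{align*}
\mathrm{Ent}(w_{(a,b]})-\mathrm{Ent}(w')&=E(\rho\log\rho)+E\bigl((\rho-1)(\log p_{a,b}-\Phi(Y))\bigr)\\
&\le\log2+E|\log p_{a,b}-\Phi(Y)| .
\end{align*}
We conclude with Lemma~\ref{lem:add}(i).
\end{proof}

We now show that \eqref{eq:cut} makes the defects small on average. Finding good scales by telescoping entropies is in the spirit of the entropy decrement argument of \citet{Ta}.

\begin{lemma}\label{lem:budget}
The sum of the numbers $\mathrm{def}(I)-2$, over any collection of blocks, is at most $2An\log n$.
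\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:budget}]
For $a\le b$, let $N_a(b)$ be the volume of the set of $z\in\R^{(b,n]}$ such that $(w_{(a,b]},z)\in\cK_{(a,n]}$. It depends only on $w_{(a,b]}$, is a.s.\ positive, and is nondecreasing in $a$. The uniform law on $\cK_{(a,n]}$ has marginal density $N_a(b)/Z(a,n)$ on $(a,b]$. Define
\[
L_a(b)=\frac{p_{a,b}(w_{(a,b]})\,Z(a,n)}{N_a(b)},\qquad k_a(b)=E\log L_a(b),\qquad g_b(a)=E\log\frac{N_b(b)}{N_a(b)}.
\]
The number $k_a(b)$ is the relative entropy of the law of $w_{(a,b]}$ with respect to that marginal. So it is nonnegative and nondecreasing in $b$. Since $p_{a,n}\le Z(0,a)/Z(0,n)$, condition \eqref{eq:cut} gives $k_a(n)\le A\log n$.

The number $g_b(a)$ is nonnegative and nonincreasing in $a$. The density of $w_{(0,b]}$ is $N_0(b)/Z(0,n)$, and $N_b(b)=Z(b,n)$. By Jensen's inequality and \eqref{eq:cut},
\[
g_b(0)\le\log\frac{Z(0,b)Z(b,n)}{Z(0,n)}\le A\log n .
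\]

For a block $I$, write
\[
\log p_{a,b}=\log\frac{L_a(a')N_{b'}(b)}{Z(a,n)}+\log\frac{L_a(b)}{L_a(a')}-\log\frac{N_{b'}(b)}{N_a(b)} .
\]
The first term is a function of $Y$. The second has mean $k_a(b)-k_a(a')$. Its negative part has mean at most $1$, because $E(L_a(a')/L_a(b))\le1$. The last logarithm is nonnegative, with mean $g_b(a)-g_b(b')$. If $I$ has level $i$ and $r=4^{i-1}$, this gives
\[
\mathrm{def}(I)-2\le\bigl[k_a(a+3r)-k_a(a+r)\bigr]+\bigl[g_b(b-3r)-g_b(b-r)\bigr].
\]
Both brackets are nonnegative, and the intervals $[4^{i-1},3\cdot4^{i-1}]$ are disjoint. So for fixed $a$ the first brackets sum over $i$ to at most $A\log n$. For fixed $b$, so do the second ones. Each of $a$ and $b$ takes at most $n$ values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:polytope}]
\emph{(i) Choice of a tree.} Let $L=\lfloor\log_4(n/2)\rfloor\ge1$, so that $\log n\le4L$. Each block of level $L$ is the root of a quaternary tree whose leaves are singletons. There are at least $n/2$ such roots. Pick one uniformly, and then pick one of its leaves uniformly. Any given singleton or block is this leaf, or one of its ancestors, with probability at most $2/n$.

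Call a block \emph{good} if its defect is at most $144A$. Call a leaf $\{i\}$ \emph{good} if $P(w_i\ge2u_0)\ge3/4$. By \eqref{eq:room}, the chosen leaf fails to be good with probability at most $1/8$. By Lemma~\ref{lem:budget}, the expected sum of the defects of its $L$ ancestors is at most $2L+4A\log n\le18AL$. So with probability at least $3/4$, at least $L/2$ of them are good. We can therefore fix a root for which at least half of the leaves are good and have at least $L/2$ good ancestors.

\emph{(ii) Ranks.} We assign to the vertices of this tree a variant of the Horton--Strahler number. A leaf has rank $0$ if it is good, and $-\infty$ otherwise. The rank $\mathrm{rk}(I)$ of a block is the largest rank of its children, except that for a good block we take
\[
\mathrm{rk}(I)=\max\Bigl(\max_j\mathrm{rk}(I_j),\ 1+\min\bigl(\mathrm{rk}(I_2),\mathrm{rk}(I_4)\bigr)\Bigr).
\]
Then $2^{\mathrm{rk}(I)}$ is at least the average of $2^{\mathrm{rk}(I_j)}$ over the children. For a good block it is at least $8/7$ times this average. Hence the rank $y_*$ of the root satisfies
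\begin{equation}\label{eq:rank}
2^{y_*}\ge\tfrac12(8/7)^{L/2}.
\end{equation}

\emph{(iii) Accelerations.} Let $k_*=145A$ and $q=\lceil512k_*\rceil$. For an integer $y=(q+1)r+j$, with $r\ge0$ and $0\le j\le q$, put
\[
u(y)=2^ru_0,\qquad k(y)=\max(k_*,\ 2k_*-j/512).
\]
We claim that each vertex $I$ has a $(u(y),k(y))$-acceleration for all $0\le y\le\mathrm{rk}(I)$. For a good leaf, take $w_i'=w_i/2$, which loses entropy $\log2$. By Lemma~\ref{lem:add}(i), a block inherits the accelerations of its children. It remains to pass from $y$, for $I_2$ and $I_4$, to $y+1$ for a good block $I$. If $j<q$, this is Lemma~\ref{lem:step}. If $j=q$, then $k(y)=k_*$, and this is Lemma~\ref{lem:add}(ii).

By \eqref{eq:rank} and Lemma~\ref{lem:add}(i), the whole interval $(0,n]$ has a $(u,2k_*)$-acceleration $w'$ with $u\ge cu_0n^{c/A}$, for an absolute constant $c$.

\emph{(iv) Conclusion.} Since $w$ is uniform on $\cK_{(0,n]}$ and $w'$ takes values in that set, the relative entropy of $w'$ with respect to $w$ is $\mathrm{Ent}(w)-\mathrm{Ent}(w')\le2k_*$. Let $\Sigma$ and $\Sigma'$ be the sums of the coordinates of $w$ and $w'$. The variable $\Sigma$ has a log-concave density; let $\sigma^2$ be its variance. By the entropy inequality and the third fact above,
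\[
\frac{3u}{8\sigma}\le\frac{E\Sigma-E\Sigma'}{2\sigma}\le2k_*+\log E\exp\Bigl(\frac{E\Sigma-\Sigma}{2\sigma}\Bigr)\le2k_*+2 .
\]
So the density of $\Sigma$ is at most $1/\sigma\le CA/u\le CAu_0^{-1}n^{-c/A}$.
\end{proof}

\end{document}
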